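\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\usepackage{sectsty}
\allsectionsfont{\sffamily}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{clm}{Claim}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}

\begin{document}
\title{The Burris--Schelp conjecture via fixable boards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A proper edge-coloring is \emph{vertex-distinguishing} if no two vertices see
the same set of colors. If a graph has $n_d$ vertices of degree $d$, then such
a coloring with $k$ colors requires $n_d\le\binom kd$ for every $d$. Burris and
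Schelp conjectured in 1997 that, for a graph with no isolated edge, these
inequalities guarantee a vertex-distinguishing coloring with $k+1$ colors. We
prove this conjecture in full, with no assumption on the order or the degrees
of the graph.

Our main tool is \emph{fixability}, which Cranston and Rabern introduced to
study Kempe changes as a game played on lists of colors. We play their game on
the color sets that \emph{no} vertex sees, and show that the extra color
supplies enough of these sets to win. The proof does not use a computer.
\end{abstract}

\section{Introduction}
Imagine that we must properly color the edges of a graph so that each vertex
can be recognized from the colors on its edges. A natural plan is to start
with any proper coloring and deal with the vertices one at a time, using Kempe
changes to steer each new vertex to a set of colors that is still vacant. The
trouble is that a Kempe path has a second end, and changing the colors there
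may undo earlier work. We can repair the damage with another Kempe change, and
then another, until the process stops at a vacant set. The net effect is that
one vacant set moves along with our vertex, and the graph decides which one.
So we are playing a game against the graph.

Cranston and Rabern \cite{CR}, building on \cite{Rabern}, studied such a game
for ordinary edge-coloring. One player names two colors, an opponent pairs up
the lists that contain just one of them, and the first player chooses the pairs
in which to exchange the colors. They call a position \emph{fixable} if the
first player can win from it. By letting the vacant sets take part in this
game, we prove the following conjecture. Here $n_d$ is the number of vertices
of degree $d$, and a proper edge-coloring is \emph{vertex-distinguishing} if
distinct vertices see distinct sets of colors.

\begin{conjecture}[Burris and Schelp \cite{BS}]\label{conj}
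Let $G$ be a simple graph with no isolated edge and at most one isolated
vertex. If $n_d\le\binom kd$ for all $d\ge1$, then $G$ has a
vertex-distinguishing edge-coloring with $k+1$ colors.
\end{conjecture}

\begin{thm}\label{main}
Conjecture \ref{conj} is true.
\end{thm}

So if $k(G)$ is the least such $k$, then the number of colors needed is always
$k(G)$ or $k(G)+1$. Complete graphs show that both values occur. The
conjecture was proved for unions of cycles and for unions of paths by Balister,
Bollob\'as, and Schelp \cite{BBS}, and for graphs with $\delta\ge5$ and
$\Delta\ge\sqrt{2|V(G)|}+4$ by Balister, Kostochka, Li, and Schelp \cite{BKLS}.
For general graphs, Bazgan, Harkat-Benhamdine, Li, and Wo\'zniak \cite{BHLW}
showed that $|V(G)|+1$ colors suffice. Gao, Shan, Wang, and Zhou \cite{GSWZ}
gave the bound $\lfloor5.5k(G)+6.5\rfloor$, as well as $k(G)+3$ for regular
graphs of degree at least $\log_2|V(G)|\ge 8$. Recently Czerwi\'nski \cite{Cz}
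proved an asymptotic version for regular graphs of fixed degree, and Gao, Qin,
and Shan \cite{GQS} proved an analogue for digraphs. (The problem is also the
subject of the very recent preprint \cite{recent}, whose results we have not
examined and do not use.)

Besides fixability, we borrow two ideas. Joining Kempe paths end to end, and
using them to balance color counts, goes back at least to \cite{BKLS}.
Switching in the graph of unused pairs is a standard technique for triple
systems and cycle packings \cite{AHM,BH}, and Lemmas \ref{graph} and \ref{pair}
are in that spirit. The only result that we use without proof is
Lemma \ref{star}.

Multigraphs have no loops. Throughout, a \emph{coloring} is a proper
edge-coloring with colors from $[q]=\{1,\dots,q\}$. We write $S(x)$ for the set
of colors seen by a vertex $x$, and $M(x)=[q]\setminus S(x)$ for the set it
misses. A coloring \emph{separates} a set $U$ of vertices if the sets $S(x)$
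with $x\in U$ are distinct; if such a coloring exists, then $U$ is
\emph{separable}. We abbreviate $T\cup\{a\}$ to $T+a$ and $T\setminus\{a\}$ to
$T-a$, and write $(a\,b)$ for the transposition of colors $a$ and $b$. We will
often need the identity
\begin{equation}\label{identity}
\ell\binom{p-1}{\ell-1}=p\binom{p-2}{\ell-2}+\binom{p-2}{\ell-1}.
\end{equation}

\section{Separating one more vertex}
Our aim in this section is to enlarge a separable set. We first describe what
Kempe changes do to the vacant color sets. We then turn this description into
a game that makes no mention of the graph, and find out when the game can be
won.

\subsection{Holes and chains}
Fix a coloring of a multigraph that separates $U$. A \emph{hole} is a subset of
$[q]$ that is not $S(x)$ for any $x\in U$. The \emph{pieces} are the holes and
the vertices outside $U$. Let $\tau=(a\,b)$. A hole $T$ is \emph{movable} if
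$\tau T$ is not a hole, and a vertex $x\notin U$ is \emph{movable} if
$\tau S(x)\ne S(x)$. To \emph{move} a piece is to apply $\tau$ to its set.

Take the subgraph formed by the edges colored $a$ or $b$, and add a \emph{link}
between $x,y\in U$ whenever $S(y)=\tau S(x)\ne S(x)$. A linked vertex sees just
one of $a,b$ and is in only one link. So the components of the resulting
multigraph are paths and cycles; we call them \emph{chains}. To \emph{swap} a
chain is to exchange $a$ and $b$ on its colored edges. This applies $\tau$ to
$S(x)$ for each vertex $x$ of the chain, and changes no other $S(x)$.

\begin{lem}\label{chains}
The movable pieces correspond bijectively to the ends of the chains that are
paths. Swapping any set of chains gives a coloring that separates $U$, and
moves exactly the pieces at the ends of these chains.
\end{lem}
\begin{proof}
The ends are the unlinked vertices that see just one of $a,b$. Such a vertex
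$x$ is either a movable vertex outside $U$, or a vertex of $U$ for which
$\tau S(x)$ is a (movable) hole. Each movable piece arises once in this way.
When a chain is swapped, its linked vertices exchange their sets, its vertices
that see both colors keep their sets, and an end $x\in U$ fills the hole
$\tau S(x)$ and vacates $S(x)$.
\end{proof}

Let $C$ and $P$ be disjoint sets of colors. A \emph{slice} with \emph{core} $C$
and \emph{pot} $P$ is the family of all $T\subseteq P$ of a given size such
that $C\cup T$ is a hole. A swap of two colors of $P$ (a \emph{swap in $P$})
does not change the size of a slice. The \emph{degree} of a color in a family
is the number of members containing it. A slice is \emph{balanced} if the
degrees of any two colors of $P$ differ by at most two.

Sometimes we want two pieces to move together. Given $\tau=(a\,b)$, we may
\emph{tie} any disjoint pairs of movable pieces. The ties join the chains end
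to end into \emph{clusters}, and each cluster has at most two untied pieces.
To \emph{tie a slice}, where $a,b\in P$, we tie as many as possible of its
movable members containing $a$ to movable members containing $b$. If $a$ has
the larger degree, then the untied movable members all contain $a$, and their
number is the difference of the two degrees. Hence swapping clusters keeps both
degrees between their old values. In particular, a balanced slice that is tied
stays balanced.

\begin{lem}\label{balance}
A slice with pot $P$ can be balanced by swaps in $P$. Given two vertices
$v,w\notin U$, this can be done without changing $|S(v)\cap S(w)|$.
\end{lem}
\begin{proof}
Suppose the degree of $a$ exceeds that of $b$ by at least three. Tie the slice,
tie $v$ to $w$ if both are movable, and swap a cluster with an untied member of
the slice. This transfers one or two units of degree from $a$ to $b$, so it
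reduces the sum of the squares of the degrees. It preserves
$|S(v)\cap S(w)|$, since it applies $(a\,b)$ to both sets or to neither.
\end{proof}

\subsection{Fixable boards}
A \emph{board} consists of a pot $P$, a family $\HH$ of $\ell$-subsets of $P$
with $\ell\ge2$, and two subsets of $P$ called \emph{tokens}. We always write
$p=|P|$. When $\ell=2$, we view $\HH$ as a graph with vertex set $P$. We need
two kinds of boards.
\begin{itemize}
\item A \emph{list board} $(\HH,R,X)$ has $|R|=\ell-1$ and $|X|=2$. It is
\emph{won} if $R+x\in\HH$ for some $x\in X\setminus R$.
\item A \emph{pair board} $(\HH,s,t)$ has $\ell=2$ and tokens $\{s\}$ and
$\{t\}$. It is \emph{won} if $s$ and $t$ are distinct and have a common
neighbor.
\end{itemize}
The pieces of a board are its tokens and the members of $\HH$. Given a
transposition $\tau$ of $P$, a token is movable if $\tau$ changes it, and
$T\in\HH$ is movable if $\tau T\notin\HH$. The next definition is adapted from
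\cite{CR}.

\begin{defn}
A board is \emph{fixable} if either
\begin{enumerate}
\item[(1)] it is won; or
\item[(2)] for some transposition of $P$, however the movable pieces are
divided into parts of size at most two, we can reach a fixable board by moving
the pieces in some of the parts.
\end{enumerate}
A board that is not fixable is \emph{stuck}.
\end{defn}

For each stuck board and each transposition, we fix a partition for which every
choice of parts leads to a stuck board. If a part has two pieces, then each is
the \emph{partner} of the other. When we move a piece of a stuck board, we move
its partner (if any) with it, so the board remains stuck.

In a coloring of $G-vw$, we write $R_v$ and $R_w$ for the sets of colors seen
by $v$ and $w$.

\begin{lem}\label{realize}
Let $vw$ be an edge of $G$ with $v,w\notin U$, and fix a coloring of $G-vw$
that separates $U$. Let $P$ be a set of colors with $R=R_w\cap P$ nonempty, and
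let $\HH$ be the slice of $(|R|+1)$-sets with core $R_w\setminus P$ and pot
$P$. By swapping in $P$ and then coloring $vw$ from $P$, we can separate
\begin{enumerate}
\item[(a)] $U+w$, if $(\HH,R,X)$ is fixable and $X\cap R_v=\emptyset$;
\item[(b)] $U+v+w$, if $(\HH,R,X)$ is fixable, $R_v\cap P=\emptyset$, and
$R_v+x$ is a hole for both $x\in X$;
\item[(c)] $U+v+w$, if $(\HH,s,t)$ is fixable, $R=\{t\}$, and
$R_v=(R_w\setminus P)+s$.
\end{enumerate}
\end{lem}
\begin{proof}
We follow a winning strategy on the board, and let the chains supply the
partitions, by Lemma \ref{chains}. The members of $\HH$ stand for holes, and
$R$ stands for $w$. In (c), the token $\{s\}$ stands for $v$.

In (a) and (b), suppose that the chosen transposition is $(x\,z)$, with
$x\in X$ and $z\notin X$. If $z$ already satisfies the condition required of
the elements of $X$, then $X$ forms a part by itself, and moving it needs no
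swap. Otherwise $X$ stands for the movable piece $v$ in (a), and for the
movable hole $R_v+x$ in (b). Either way, the condition on $X$ is maintained.
It is also maintained when the transposition fixes $X$.

When the board is won, we give $vw$ the winning color, that is, the element $x$
or the common neighbor. Now $S(w)$ is a hole, and in (b) and (c) the set $S(v)$
is a different hole.
\end{proof}

\subsection{Fixability of graphs}
We begin with list boards $(\Gamma,\{r\},X)$ in which $\Gamma$ is a graph. A
path in $\Gamma$ is \emph{good} if it has odd length and joins $r$ to a vertex
of $X$, or if it has even length and joins the two vertices of $X$.

\begin{lem}\label{graph}
The board $(\Gamma,\{r\},X)$ is fixable if $\Gamma$ has a good path, or if
$\Gamma$ has at least $p-1$ edges.
\end{lem}
\begin{proof}
On a stuck board, $r$ has no neighbor in $X$. This forces the opponent's hand
in two ways. Let $x\in X-r$.
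\begin{enumerate}
\item[(F1)] If $z$ is a neighbor of $x$, move $\{r\}$ by $(r\,z)$. Its partner
must be the edge $xz$. So $(\Gamma-xz+xr,\{z\},X)$ is stuck.
\item[(F2)] If $y$ is a neighbor of $r$, move $X$ by $(x\,y)$. Its partner must
be the edge $ry$. So $(\Gamma-ry+rx,\{r\},X-x+y)$ is stuck.
\end{enumerate}
Suppose that some stuck board has a good path $x_0\cdots x_m$, and choose the
board and path to minimize $m$. If $m$ is even, then by symmetry $x_0\ne r$,
and (F1) with $z=x_1$ makes $x_1\cdots x_m$ a shorter good path. So $m$ is odd,
$m\ge3$, and we may take $x_0=r$. If $r\in X$, we first apply (F1) with $x=x_m$
and $z=x_{m-1}$, and use the good path $x_{m-1}\cdots x_0x_m$ instead. So we
may assume that $r\notin X$. Now (F2), with $x\in X-x_m$ and $y=x_1$, makes
$x_1\cdots x_m$ a shorter good path. This proves the first statement.

Call $r$ and the two vertices of $X$ the \emph{terminals}. If all of them lie
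in one component, then a spanning tree of that component contains a good path.
So the graph of a stuck board is disconnected, and if it has at least $p-1$
edges, then it has a cycle $Z$. Among such boards with pot $P$, choose one with
fewest components. Subject to this, choose the board and $Z$ to maximize
$|\{r\}\cap V(Z)|+|X\cap V(Z)|$.

Some terminal $t$ lies outside the component of $Z$, so some $z\in V(Z)$ is not
a terminal. Move a token containing $t$ by $(t\,z)$. If its partner is an edge,
then afterward that edge joins two formerly different components. So the
number of components does not increase, and it decreases if the edge was on
$Z$. Hence $Z$ survives. But $Z$ has gained a terminal and lost none, a
contradiction.
\end{proof}

\subsection{Fixability of larger sets}
For $\ell\ge2$ and $j\ge1$, let $g(\ell,j)$ be the least $g$ such that every
list board of $\ell$-sets with $p=\ell+j$, $X\not\subseteq R$, and
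$|\HH|\ge g$ is fixable. Lemma \ref{graph} says that $g(2,j)\le j+1$.

\begin{lem}\label{recursion}
Let $p=\ell+j$. If $\ell\ge3$, then
$\ell\,g(\ell,j)\le p\,g(\ell-1,j)+3$. Consequently,
$g(\ell,j)\le\binom{p-1}{\ell-1}$ for all $\ell\ge2$.
\end{lem}
\begin{proof}
Consider a stuck board with $X\not\subseteq R$, and let $h_z$ be the degree of
$z$ in $\HH$. Pick $c\in R\setminus X$. We have $h_c\le g(\ell-1,j)-1$, since
otherwise we could win in the pot $P-c$, using only the members of $\HH$ that
contain $c$. For $z\in P$, let $\delta_z$ be the number of the two sets
$P\setminus R$ and $X$ that contain $z$. This is the number of tokens movable
by $(c\,z)$. Moving all movable members of $\HH$ would make the degree of $c$
equal to $h_z$. So moving all parts without a token makes it at least
$h_z-\delta_z$. The new board is stuck and has the same tokens, so
\begin{equation}\label{degrees}
h_z\le g(\ell-1,j)-1+\delta_z\quad\text{for all }z\in P.
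\end{equation}
Since $\sum_z\delta_z=j+3$, summing gives
$\ell(|\HH|+1)\le p\,g(\ell-1,j)+3$. This proves the first statement. The
second follows by induction on $\ell$, since \eqref{identity} gives
$p\binom{p-2}{\ell-2}+3<\ell\binom{p-1}{\ell-1}+\ell$.
\end{proof}

At one point we will need a stronger bound. To get it, we save one unit in a
small case.

\begin{lem}\label{small}
$g(3,2)\le5$.
\end{lem}
\begin{proof}
Consider any stuck board with $\ell=3$, $p=5$, $X\not\subseteq R$, and
$|\HH|\ge5$. By \eqref{degrees}, $h_z\le2+\delta_z$ for all $z$. These bounds
sum to $15$, so all of them are tight and $|\HH|=5$. We take complements in
$P$. The token $R$ becomes a triple $L$, and $\HH$ becomes a graph $\Psi$ in
which each $z$ has degree $3-\delta_z$, where $\delta_z$ counts the sets among
$L,X$ that contain $z$. For $x\in X\cap L$, the pair $L-x$ is not an edge. All
of this remains true after each move that keeps $X\cap L$ nonempty.

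We first show that if $X\cap L=\{x\}$, then $x$ has no neighbor in $L$. Say
$L=\{x,z,z'\}$ and $xz'$ is an edge. Move $X$ by $(x\,z)$. Its partner must be
$xz'$, so the degree of $z$ rises from two to three. But $z$ is now in
$X\cap L$, so it should have degree one.

Next suppose that $X=\{x,x'\}$ and $L=\{x,x',z\}$. Now $z$ has no neighbor in
$X$, so it is adjacent to both vertices of $R$. A vertex $c\in R$ has degree
three, so it has a neighbor in $X$, say $x$. Move $L$ by $(c\,x')$. Its partner
must be $cz$. Afterward $X\cap L=\{x\}$ and $x$ has the neighbor $c\in L$, a
contradiction.

So $X=\{x,x'\}$ and $L=\{x,z,z'\}$, with $x'\in R$. Now $z'$ has no neighbor in
$L$, so $x'z'$ is an edge. Move $L$ by $(x'\,z)$. Its partner must be $x'z'$,
and we reach the case $X\subseteq L$, which was just excluded.
\end{proof}

\begin{cor}\label{strong}
If $\ell\ge4$ and $j\ge2$, then
$(\ell+j+1)(g(\ell,j)+1)\le\ell\binom{\ell+j}{\ell}+3$.
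\end{cor}
\begin{proof}
We use induction on $\ell$. Lemmas \ref{recursion} and \ref{small} give
$g(4,2)\le8$, as needed. For $j\ge3$, put $\Pi=(j+1)(j+3)(j+4)$. Two
applications of Lemma \ref{recursion} give $12(g(4,j)+1)\le\Pi+3j+33$. As
$4\binom{j+4}4=\Pi(j+2)/6$, it suffices that $(j+5)(3j+33)\le\Pi(j-1)$. This is
an equality for $j=3$, and the ratio of the left side to the right side
decreases with $j$.

For $\ell\ge5$, put $p=\ell+j$ and $N=\binom p\ell$. By Lemma \ref{recursion}
and induction,
\[
\ell(g(\ell,j)+1)\le p(g(\ell-1,j)+1)+3-j\le(\ell-1)\ell N/p+4.
\]
Thus $g(\ell,j)+1\le(\ell-1)N/p+1\le\ell N/(p+1)$. The last step holds because
$(j+1)N\ge3\binom p2\ge p(p+1)$.
\end{proof}

\subsection{Fixability of pair boards}
Let $(\Gamma,s,t)$ be a pair board with $s\ne t$, and let $X$ consist of two
neighbors of $s$. If the list board $(\Gamma-s,\{t\},X)$ is fixable, then so is
the pair board: let $X$ stand for the edges from $s$ to $X$, as in the proof of
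Lemma \ref{realize}(b). So by Lemma \ref{graph}, the pair board is fixable if
$s$ lies on an even cycle, or if $s$ has degree at least two and $\Gamma-s$ has
at least $p-2$ edges. The same holds for $t$.

\begin{lem}\label{pair}
Let $(\Gamma,s,t)$ be a stuck pair board with $s\ne t$.
\begin{enumerate}
\item[(a)] $\Gamma$ has at most $p$ edges.
\item[(b)] If $p=5$, then $\Gamma$ has at most four edges.
\item[(c)] If $p=6$ and $\Gamma$ has six edges, then $\Gamma$ is connected, its
vertices of odd degree are exactly $s$ and $t$, and it has at most four
independent sets of size three.
\end{enumerate}
\end{lem}
\begin{proof}
For $z\notin\{s,t\}$, consider moving by $(s\,z)$, one at a time, all parts
without a token. We call this \emph{sweeping toward $z$}. Each step changes
the degree of $s$ by at most two, and its final degree is within one of the
original degree of $z$.

(a) Suppose that $\Gamma$ has more than $p$ edges. Then no token can ever have
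degree two or three. If $s$ has degree at least four, then $\Gamma-s$ has at
most $p-3$ edges. So some $z\ne t$ has degree at most one in $\Gamma-s$, and
sweeping toward $z$ gives $s$ degree two or three at some step. Hence both
tokens have degree at most one. Now some $z$ has degree at least three, and
sweeping toward it gives the same contradiction.

(b,c) Suppose that $p\in\{5,6\}$ and $\Gamma$ has exactly $p$ edges. No token
can ever have degree two. Suppose $s$ is isolated. Either some $z\ne t$ has
degree at least three, or $z=t$ has degree at least four. In both cases, at
least two edges at $z$ lie in parts for $(s\,z)$ without a token. So we can
move exactly two edges to $s$, a contradiction. Suppose $s$ has degree four.
Since $t$ is not isolated, some $z\ne t$ has degree at most one. Sweeping
toward $z$ would lower the degree of $s$ by at least two, so moving one or two
suitable parts lowers it by exactly two, again a contradiction. Thus the tokens
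have odd degree, on every such board.

Let $z$ be another vertex of odd degree. The number of edges movable by
$(s\,z)$ is even. Each part without a token has an even number of edges, since
moving it leaves the degree of $s$ odd. So $\{s\}$ has no partner, and we can
move it to $z$ without changing $\Gamma$. In this way the tokens can reach any
two vertices of odd degree, so no vertex has two neighbors of odd degree. Hence
the odd degrees sum to at most $p$. There are at least four of them, so at most
two vertices have even degree, and each of these has degree at most two. The
degree sum is then at most $p+4<2p$, a contradiction.

So only $s$ and $t$ have odd degree, and $\Gamma$ decomposes into an
$s,t$-path and cycles. The path does not have length two. If $p=5$, then
$\Gamma$ consists of the edge $st$ and a $4$-cycle. This cycle contains a
token, which is impossible. If $p=6$, then $\Gamma$ consists of the edge $st$
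and a $5$-cycle, or of a path of length three and a triangle. As $s$ and $t$
have no common neighbor, the path and the cycle share exactly one vertex. The
first graph has three independent triples. The second has two or four,
according as the shared vertex is an end of the path or not.
\end{proof}

\section{The conjecture of Burris and Schelp}
We now prove Theorem \ref{main}. Lemma \ref{recursion} will let us separate any
vertex that has a neighbor still to be dealt with. So the difficulty lies in
the last vertex of a component. We handle it together with a well-chosen
neighbor, after shrinking the pot as far as we can.

\subsection{A minimal inseparable set}
Let $G$ and $k$ be as in Conjecture \ref{conj}, and put $q=k+1$. Note that
$\Delta(G)\le k$. Let $V_2$ be the set of vertices of degree at least two.
Identify all the leaves, if there are any, to a single vertex outside $V_2$,
and call the resulting multigraph $G$ again. It has no loops and has maximum
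degree at most $k$. Each of its colorings gives distinct colors to the original
leaves, so it suffices to show that $V_2$ is separable. At least one coloring
exists, by the following extension of Vizing's theorem.

\begin{lem}[Chetwynd and Hilton \cite{CH}]\label{star}
If some vertex of a multigraph is incident to all of its multiple edges, then
the multigraph is $(\Delta+1)$-edge-colorable.
\end{lem}

If $U\subseteq V_2$ omits $i$ vertices of $V_2$ of degree $d$, then the number
of holes of size $d$ is at least
\begin{equation}\label{supply}
\binom qd-\binom kd+i=\binom{q-1}{d-1}+i.
\end{equation}

\begin{lem}\label{free}
In a multigraph with maximum degree less than $q$, let $U$ be separable, and
let $w\notin U$ have degree $e\ge2$. If $w$ has a neighbor $v\notin U$ and
there are at least $\binom{q-1}{e-1}$ holes of size $e$, then $U+w$ is
separable.
\end{lem}
\begin{proof}
Let $X$ consist of the color of an edge $vw$ and a color missing at $v$.
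Uncolor this edge, and apply Lemmas \ref{recursion} and \ref{realize}(a) with
$P=[q]$.
\end{proof}

For the rest of the proof, suppose that $W\subseteq V_2$ is a minimal set that
is not separable. By Lemma \ref{star}, $W$ is nonempty. By Lemma \ref{free}, no
vertex of $W$ has a neighbor outside $W$, so $W$ induces a union of simple
components of $G$. Since $n_k\le1$, minimality shows that no vertex of $W$ has
degree $k$. Thus all degrees in $W$ lie between $2$ and $q-2$.

Let $w\in W$. In each coloring that separates $W-w$, some $u\in W-w$ has
$S(u)=S(w)$; we call $u$ the \emph{twin} of $w$. Let $m\in M(w)$ and
$c\in S(w)$, and put $\tau=(c\,m)$. To \emph{trade $m$ for $c$} is to swap the
chain at $w$, which replaces $m$ by $c$ in $M(w)$. Trades have two useful
properties.
\begin{enumerate}
\item[(T1)] For a neighbor $v$ of $w$, a trade either leaves $S(v)$ alone or
replaces it by $\tau S(v)$. If $vw$ has color $c$, then the latter happens, and
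$vw$ gets color $m$. Otherwise $vw$ keeps its color.
\item[(T2)] If $\tau S(w)$ is a hole, then the chain at $w$ ends at $u$. So $u$
remains the twin, and the family $\{S(x):x\in W-u-w\}$ does not change.
\end{enumerate}
Property (T1) is immediate. For (T2), note that moving $w$ without moving the
hole $\tau S(w)$ would separate $W$.

\subsection{Choosing an edge}
The opponent has no defense when the degrees themselves give a bipartition.

\begin{lem}\label{parity}
Some edge joins two vertices of $W$ whose degrees have the same parity.
\end{lem}
\begin{proof}
Suppose not, and fix $w\in W$. Choose a coloring that separates $W-w$ and a
hole $H$ of size $d_G(w)$ so as to minimize $|S(w)\setminus H|$. Pick
$a\in S(w)\setminus H$ and $b\in H\setminus S(w)$, and put $\tau=(a\,b)$. By
minimality, $\tau H=S(x)$ for some $x\in W-w$, and the chain at $w$ ends at
$x$.

This chain lies in $W$. Direct each of its edges colored $a$ away from the end
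whose degree has the parity of $d_G(w)$, and each of its edges colored $b$
toward that end. A vertex that sees both colors now has one edge in and one
edge out. Two linked vertices have the same degree and see different colors
from $\{a,b\}$, so one is a sink and the other a source; direct the link from
the sink to the source. The chain is now a directed path. But both of its ends
see $a$ and have degree $d_G(w)$, so both are sources, a contradiction.
\end{proof}

Fix such an edge $vw$, and write
\[
d=d_G(v)\le d_G(w)=e,\qquad j=q-e\ge2.
\]
So either $d=e$ or $d\le e-2$. Next we make $v$ and $w$ share nearly as many
colors as possible.

\begin{lem}\label{nested}
Some coloring of $G-vw$ separates $W-v-w$ and has $|R_v\setminus R_w|\le1$,
with equality if $d=e$.
\end{lem}
\begin{proof}
Let $Q$ be the component containing $vw$, and take a coloring that separates
$W\setminus V(Q)$. Replace $vw$ by $j$ parallel edges. The maximum degree is
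still at most $k$, so we can recolor $Q$ by Lemma \ref{star}. Using
Lemma \ref{free}, add the vertices of $Q-v-w$ to the separated set in
nonincreasing order of their distance from $\{v,w\}$. Now delete the $j$
parallel edges. Of the $j+1$ colors missing at $w$, at least $j$ are missing at
$v$. So we are done unless $d=e$ and $R_v=R_w$.

In that case, color $vw$, so that $S(v)=S(w)$, and take holes with respect to
$W-v-w$. If some trade moves $w$ but not $v$, then we are done. So assume that
this never happens, in any sequence of trades. Then every trade swaps a chain
with ends $v$ and $w$, and no hole ever moves. Let $x\ne v$ be a neighbor of
$w$, and let $H$ be a hole of size $d_G(x)$. Pick $\alpha\in S(x)\setminus H$
and $\beta\in H\setminus S(x)$. We show that trades can replace $S(x)$ by
$S(x)-\alpha+\beta$. Repeating this gives $S(x)=H$, which is absurd.

Call a trade \emph{quiet} if its two colors are both in $S(x)$ or both in
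$M(x)$. A quiet trade leaves $S(x)$ alone. If $M(w)\subseteq M(x)$, then
quietly arrange that $\beta\in M(w)$, and trade $\beta$ for $\alpha$. If
$M(w)\subseteq S(x)$, then quietly arrange that $\alpha\in M(w)$, and trade
$\alpha$ for $\beta$. By (T1), either $S(x)$ changes as desired, or it is
unchanged and, since $j\ge2$, the set $M(w)$ now meets both $S(x)$ and $M(x)$.

So assume that $M(w)$ meets both sets. Unless $wx$ already has color $\alpha$,
quietly bring $\alpha$ into $M(w)$ and then quietly trade it for the color of
$wx$. Also bring $\beta$ quietly into $M(w)$. By (T1), trading $\beta$ for
$\alpha$ now changes $S(x)$ as desired.
\end{proof}

One pair of degrees is easiest to handle directly.

\begin{lem}\label{top}
If $d=e\ge3$, then $j\ge3$.
\end{lem}
\begin{proof}
Suppose that $d=e=q-2$. At most $q-1$ vertices of $W$ have this degree. Take
the coloring from Lemma \ref{nested}; say $v$ misses $\{r,m_1,m_2\}$ and $w$
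misses $\{s,m_1,m_2\}$. The pairs missed by the other vertices of $W$ of degree
$q-2$ form a graph on $[q]$ with at most $q-3$ edges. Suppose it contains all
four pairs $rm_i$ and $sm_i$. Pick $c$ in another component, and swap the
$(r\,c)$-chain at $v$. This moves at most one hole, so one of $cm_1,cm_2$ is
still a nonedge. In every case, we can color $vw$ so that $S(v)\ne S(w)$ and
one of these sets is a hole. By symmetry, we get a coloring that separates
$W-w$ in which the twin $u$ of $w$ is not $v$.

Let $\Phi$ be the graph on $[q]$ formed by the pairs $M(x)$, where
$x\in W-u-w$ has degree $q-2$. It has at most $q-3$ edges. So it has at least
three components, and at least four if it has a cycle. Let $Q$ be the component
containing the edge $M(v)$. Write $M(w)=\{m,m'\}$, and let $a$ be the current
color of $vw$. We make only trades after which $m$ and $m'$ lie in different
components. By (T2), these leave $\Phi$ unchanged, so by (T1), $M(v)$ remains
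an edge of $Q$.

If $a\in V(Q)$, trade until $m,m'\notin V(Q)$, and then trade $m$ for $a$. So
we may assume that $a\notin V(Q)$. After at most one more trade, $m'$ lies in a
component other than $Q$ and that of $a$. If $m$ is adjacent to both ends of
$M(v)$, then trade $m$ for a color in a fourth component. Now if $m\notin M(v)$,
we can pick $y\in M(v)$ such that $M(v)-y+m$ is not an edge of $\Phi$, and
trade $m$ for $y$; this cannot change $M(v)$. So we may assume that
$m\in M(v)$. Finally, trade $m$ for $a$. By (T1), $M(v)$ now contains a color
outside $Q$, a contradiction.
\end{proof}

\subsection{Shrinking the pot}
A \emph{stage} is a coloring as in Lemma \ref{nested}, together with a core
$C\subseteq R_v\cap R_w$ of size at most $d-2$. Its pot is $P=[q]\setminus C$.
Put
\[
\lambda=d-|C|\ge2,\qquad\ell=e-|C|,\qquad p=|P|=\ell+j.
\]
Let $\XX$ and $\YY$ be the slices of $\lambda$-sets and of $\ell$-sets with
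this core and pot, and let $y_z$ be the degree of $z$ in $\YY$. When $d=e$, the
two slices coincide. The stage is \emph{rich} if
\[
|\XX|\ge\binom{p-1}{\lambda-1}+i\quad\text{and}\quad
|\YY|\ge\binom{p-1}{\ell-1}+i,
\]
where $i=1$ if $d<e$ and $i=2$ if $d=e$. By \eqref{supply}, the empty core
gives a rich stage. Fix a rich stage with $C$ as large as possible.

Suppose for now that $\lambda\ge3$, so that $R_v\cap R_w\cap P$ is nonempty. If
we add one of its colors $c$ to the core, then the size of each new slice is
the degree of $c$ in the old one. So we want these degrees to be large. Let
$\Omega$ be the set of colorings reachable by swaps in $P$ that have the same
value of $|R_v\cap R_w|$ and, when $d<e$, have $\XX$ balanced. By
Lemma \ref{balance}, $\Omega$ is nonempty. Let $\mu$ be the largest value of
$y_c$ over all colorings in $\Omega$ and all $c\in R_v\cap R_w\cap P$.

For $z\in P$, let $\delta_z$ be the number of the sets $R_v,R_w$ that omit $z$.
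Every coloring in $\Omega$ satisfies
\begin{equation}\label{each}
y_z\le\mu+\delta_z\quad\text{for all }z\in P.
\end{equation}
To see this, take $c\in R_v\cap R_w\cap P$ and use $(c\,z)$. Tie $\XX$ if
$d<e$, and swap all clusters except those in which $v$ or $w$ is a movable
piece. The new coloring is in $\Omega$. At most $\delta_z$ movable members of
$\YY$ stay put, so $c$ now has degree at least $y_z-\delta_z$. This proves
\eqref{each}, and summing over $z$ gives
\begin{equation}\label{total}
\ell|\YY|\le p\mu+2j+2+\ell-\lambda.
\end{equation}

\begin{lem}\label{shrink}
Either $\lambda=2$, or else $d=e$, $\ell=3$, and $j\in\{3,4\}$.
\end{lem}
\begin{proof}
Suppose that $\lambda\ge3$. First let $d<e$. Then $\ell\ge\lambda+2$, so
$p\ge\lambda+4\ge7$ and $\binom{p-2}{\lambda-1}\ge\binom{p-2}2\ge2p-4$. Put
$b=\binom{p-2}{\lambda-2}$. By \eqref{identity}, the degrees in $\XX$ sum to at
least $pb+2p-1$. A balanced slice with a degree at most $b$ has degree sum at
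most $pb+2p-2$. So throughout $\Omega$, all degrees in $\XX$ exceed $b$. The
maximality of $C$ now gives $\mu\le\binom{p-2}{\ell-2}$. By \eqref{identity}
and \eqref{total}, we get $\binom{p-2}{j-1}\le2j+2-\lambda<2j$. But $\ell\ge5$,
so $\binom{p-2}{j-1}\ge\binom{j+3}4\ge2j$, a contradiction.

So $d=e$, and $j\ge3$ by Lemma \ref{top}. The maximality of $C$ gives
$\mu\le\binom{p-2}{\ell-2}+1$. By \eqref{identity} and \eqref{total}, we get
$\binom{p-2}{j-1}\le3j+2-\ell$. This fails when $\ell\ge4$, since
$\binom{j+2}3>3j-2$. When $\ell=3$, it says that $\binom{j+1}2\le3j-1$, so
$j\le4$.
\end{proof}

\subsection{Equal degrees}
\begin{lem}\label{equal}
We have $d<e$.
\end{lem}
\begin{proof}
Suppose that $d=e$. If $\ell=2$, then $\YY$ and the tokens $R_v\cap P$ and
$R_w\cap P$ form a pair board with at least $p+1$ edges. By
Lemmas \ref{pair}(a) and \ref{realize}(c), $W$ is separable. So $\ell=3$ and
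$j\in\{3,4\}$.

For a coloring in $\Omega$, write $R_v\cap P=\{c,s\}$ and $R_w\cap P=\{c,t\}$.
Let $\Gamma$ be the graph on $P-c$ in which $xx'$ is an edge when
$\{c,x,x'\}\in\YY$. It has $y_c$ edges, and $(\Gamma,s,t)$ is stuck by
Lemma \ref{realize}(c). If $j=3$, then $|\YY|\ge12$, so \eqref{total} gives
$\mu\ge5$. This contradicts Lemma \ref{pair}(b).

So $j=4$, $p=7$, and $|\YY|\ge17$. Now \eqref{total} reads
$3|\YY|\le7\mu+10$, while $\mu\le6$ by Lemma \ref{pair}(a). Hence $\mu=6$ and
$|\YY|=17$. Choose a coloring in $\Omega$ with $y_c=6$. The two sides of
\eqref{total} differ by one, so \eqref{each} is tight for all colors except
one, say $z_0$.

Let $z\in P-c-z_0$, and consider the chains for $(c\,z)$. As \eqref{each} is
tight, its proof shows that each movable one of $v,w$ is paired with a member
of $\YY$ that contains $z$ and not $c$. Suppose that some member containing $c$
is movable. Swapping its chain leaves $R_v$ and $R_w$ alone and preserves
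$y_c+y_z$. By \eqref{each}, neither term can increase, so neither changes. Thus
one edge of $\Gamma$ is replaced by a different edge. This changes the set of
vertices of odd degree, contrary to Lemma \ref{pair}(c). So no member
containing $c$ is movable. That is, $\{x,x',z\}\in\YY$ for each edge $xx'$ of
$\Gamma-z$.

It follows that a triple in $P-c$ that is not in $\YY$ is either independent in
$\Gamma$, or consists of $z_0$ and an edge with no end equal or adjacent to
$z_0$. By Lemma \ref{pair}(c), there are at most four triples of the first
kind. Since $\Gamma$ is connected and has six edges, there are at most four of
the second kind. So $|\YY|\ge6+\binom63-8=18$, a contradiction.
\end{proof}

\subsection{Unequal degrees}
It remains to treat the case $\lambda=2$ and $\ell=e-d+2\ge4$. The plan is to
separate $v$ in such a way that it could accept a second color on $vw$. From
the point of view of $w$, this is almost as good as having a neighbor outside
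$W$.

\begin{proof}[Proof of Theorem \ref{main}]
The graph $\XX$ has at least $p$ edges, and $w$ misses at least two colors of
$P$. So we can apply Lemmas \ref{graph} and \ref{realize}(a), with the roles of
$v$ and $w$ exchanged, to get a coloring of $G$ that separates $W-w$. From now
on, holes are taken with respect to $W-w$, and all swaps are in $P$. Thus $\XX$
has at least $p-1$ edges, and still $|\YY|>\binom{p-1}{\ell-1}$. In each
coloring, let $a$ be the color of $vw$, and write $S(v)=C\cup\{a,r\}$. Note
that $ar$ is never an edge of $\XX$.

\begin{clm}\label{spare}
We can make $\YY$ balanced and give $r$ a neighbor in $\XX$.
\end{clm}
By Lemma \ref{balance}, we can make $\YY$ balanced. Suppose that $r$ is
isolated in $\XX$ whenever $\YY$ is balanced, and consider any such coloring.
For $z\in P-r$, use $(r\,z)$ and tie $\YY$. Every edge of $\XX$ at $z$ is
movable. It must belong to the cluster that passes through $v$, since otherwise
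swapping its cluster gives $r$ a neighbor. So $z$ has degree at most two in
$\XX$. As $\XX$ has at least $p-1$ edges, each $z\in P-r$ has degree exactly
two. Hence the two untied pieces of the cluster through $v$ are always edges of
$\XX$.

If $r\in M(w)$, then the $(r\,a)$-chain through $v$ ends at $w$, which is
impossible. So $r\in S(w)$, in every such coloring. But for $z\in M(w)$, the
$(r\,z)$-cluster at $w$ avoids $v$, and swapping it puts $r$ in $M(w)$. This
contradiction proves the claim.

\begin{clm}\label{few}
Suppose that $r$ has a neighbor in $\XX$. If $r\in S(w)$, then
$y_r<\binom{p-2}{\ell-2}$. If $r\in M(w)$, then $|\YY|-y_r<g(\ell,j-1)$.
\end{clm}
Let $X$ consist of $a$ and a neighbor of $r$. Uncolor $vw$, and remove $v$ from
the separated set. By Lemma \ref{realize}(b), the list board with pot $P-r$ and
token $X$ is stuck. If $r\in S(w)$, then its family consists of $y_r$ sets of
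size $\ell-1$. Otherwise it consists of $|\YY|-y_r$ sets of size $\ell$. Since
$a\notin R_w$, the claim follows from Lemma \ref{recursion} and the definition
of $g$.

\begin{clm}\label{last}
In the coloring from Claim \ref{spare}, we have $r\in M(w)$ and $j=2$.
\end{clm}
Suppose that $r\in S(w)$. Since $\YY$ is balanced, Claim \ref{few} gives
$\ell|\YY|\le p\binom{p-2}{\ell-2}+p-2$. This contradicts \eqref{identity},
because $\binom{p-2}{\ell-1}\ge p-2$. So $r\in M(w)$. The numbers $|\YY|-y_z$
sum to $j|\YY|$ and differ by at most two. If $j\ge3$, then Claim \ref{few} and
Corollary \ref{strong} give
\[
j|\YY|\le p\,(g(\ell,j-1)+1)-2\le\ell\binom{p-1}{\ell}+1
=j\binom{p-1}{\ell-1}+1,
\]
which is again a contradiction. This proves the claim.
\medskip

So $M(w)=\{r,m\}$ for some $m$. Let $u$ be the twin of $w$. Let $\Phi$ be the
graph on $P$ formed by the pairs $M(x)\subseteq P$, where $x\in W-u-w$ has
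degree $q-2$. Since $|\YY|>\binom{p-1}2$, the number of edges of $\Phi$ is
$\binom p2-|\YY|-1\le p-3$. So we can divide $P$ into three nonempty classes
with no edge of $\Phi$ between different classes. We make only trades after
which $M(w)$ is not an edge of $\Phi$. By (T2), these change neither $\Phi$
nor $\XX$.

We first put $a,r,m$ in three different classes. If $a$ and $r$ are in
different classes, then trade $m$ for a color in the third class, if necessary;
this does not affect $v$. If $a$ and $r$ are in the same class, then similarly
put $m$ in a second class, and trade $r$ for a color $c$ in the third. Suppose
that this trade leaves $S(v)$ alone. Then $r\in S(w)$, and $r$ still has a
neighbor in $\XX$. Only $p-1$ sets of size $p-2$ avoid $r$, so
$y_r\ge\binom{p-1}2+1-(p-1)=\binom{p-2}{\ell-2}$, contrary to Claim \ref{few}.
Hence $c$ replaces $r$ in $S(v)$, and we are done.

Now by (T1), trading $m$ for $a$ exchanges the roles of these two colors, and
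so does trading $r$ for $a$. We can also trade $m$ for any other color in its
class. So we can make $(a,r,m)$ any ordered triple with one color in each
class.

Since $\XX$ has more edges than $\Phi$, some edge $xx'$ of $\XX$ is not in
$\Phi$. Make $r=x$, with $a$ and $m$ in the other two classes. We have
$a\ne x'$, as $ar$ is not an edge of $\XX$. Trade $m$ for $x'$, unless $m=x'$
already, and then trade $x'$ for $a$. Both trades are allowed, since neither
$xx'$ nor $xa$ is an edge of $\Phi$. By (T1), we now have $S(v)=C\cup\{x,x'\}$.
But this set is a hole. So $W$ does not exist, and $V_2$ is separable.
\end{proof}

\section{Conclusion}
The extra color in Conjecture \ref{conj} guarantees $\binom{q-1}{d-1}$ holes of
size $d$. By Lemma \ref{recursion}, this many holes make a list board fixable,
however they are arranged. For $d=2$, this is the number of edges in a spanning
tree on the colors, and Lemma \ref{graph} explains why that is enough. Working
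with these exact counts is what lets the argument cover every $k$.

To end, we mention two directions in which we do not know how to extend the
method. The first is to decide which graphs need only $k(G)$ colors. There may
then be no holes at all, and parity obstructions appear, since each color is
seen by an even number of vertices. The second is to distinguish only
prescribed pairs of vertices, such as the adjacent pairs. Lemma \ref{chains}
relies on each vertex having at most one link. When several vertices may share
a color set, the chains can branch, and the opponent can move many pieces at
once.

\begin{thebibliography}{99}
\bibitem{AHM}
L.~D. Andersen, A.~J.~W. Hilton, and E.~Mendelsohn, \emph{Embedding partial
Steiner triple systems}, Proc. London Math. Soc. (3) \textbf{41} (1980),
557--576.

\bibitem{BBS}
P.~N. Balister, B.~Bollob\'as, and R.~H. Schelp, \emph{Vertex distinguishing
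colorings of graphs with $\Delta(G)=2$}, Discrete Math. \textbf{252} (2002),
17--29.

\bibitem{BKLS}
P.~N. Balister, A.~Kostochka, H.~Li, and R.~H. Schelp, \emph{Balanced edge
colorings}, J. Combin. Theory Ser. B \textbf{90} (2004), 3--20.

\bibitem{BHLW}
C.~Bazgan, A.~Harkat-Benhamdine, H.~Li, and M.~Wo\'zniak, \emph{On the
vertex-distinguishing proper edge-colorings of graphs}, J. Combin. Theory
Ser. B \textbf{75} (1999), 288--301.

\bibitem{BH}
D.~Bryant and D.~Horsley, \emph{Packing cycles in complete graphs}, J. Combin.
Theory Ser. B \textbf{98} (2008), 1014--1037.

\bibitem{BS}
A.~C. Burris and R.~H. Schelp, \emph{Vertex-distinguishing proper
edge-colorings}, J. Graph Theory \textbf{26} (1997), 73--82.

\bibitem{CH}
A.~G. Chetwynd and A.~J.~W. Hilton, \emph{Critical star multigraphs}, Graphs
Combin. \textbf{2} (1986), 209--221.

\bibitem{CR}
D.~W. Cranston and L.~Rabern, \emph{Edge-coloring via fixable subgraphs},
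arXiv:1507.05600 (2015).

\bibitem{Cz}
S.~Czerwi\'nski, \emph{An asymptotic version of the Burris--Schelp conjecture
for regular graphs of fixed degree}, arXiv:2611.40105 (2026).

\bibitem{GQS}
Y.~Gao, Z.~Qin, and S.~Shan, \emph{Vertex-distinguishing chromatic index of
digraphs}, arXiv:2608.01122 (2026).

\bibitem{GSWZ}
Y.~Gao, S.~Shan, G.~Wang, and Y.~Zhou, \emph{Vertex-distinguishing edge
coloring of graphs}, arXiv:2512.10827 (2025).

\bibitem{Rabern}
L.~Rabern, \emph{A game generalizing Hall's theorem}, Discrete Math.
\textbf{320} (2014), 87--91.

\bibitem{recent}
\emph{Vertex-distinguishing edge and total colorings of graphs}, preprint,
arXiv:2612.14290 (2026).
\end{thebibliography}

\end{document}
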